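\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{E}}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\won}{{\boldsymbol 1}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\begin{document}

\title[0-1 law for excited random walks]
{The zero-one law for excited random walks in i.i.d.\ cookie environments in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\textit{2020 Mathematics Subject Classification.} Primary 60K37, secondary 60F20, 60K35.}
\thanks{\textit{Key words:}\quad Cookie Environment, Excited Random Walk, Law of Large Numbers, Transience, Zero-One Law}

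\maketitle

{\footnotesize {\sc Abstract}.
We prove that an excited random walk in an i.i.d.\ elliptic cookie environment on $\Z^d$, $d\ge2$, is transient in a given direction with probability zero or one. Neither the number of cookies nor their drifts are restricted, and the ellipticity need not be uniform. We also show that every such walk has a deterministic limiting velocity.
}\vspace*{5mm}

\section{Introduction}
We start with the definition of excited random walks (ERW). They were introduced in \cite{BW03}, generalized in \cite{Ze05,Ze06}, and are surveyed in \cite{KZ13}.
Let $\U=\{\pm e_1,\ldots,\pm e_d\}$ be the set of unit vectors of $\Z^d$. A {\it cookie} is a probability vector on $\U$, and a {\it cookie environment} $\om$ places an infinite sequence of cookies $(\om(x,\cdot,i))_{i\ge1}$ at each $x\in\Z^d$. It is {\it elliptic} if all the numbers $\om(x,e,i)$ are positive. Under the {\it quenched measure} $P_\om$ the ERW $(X_k)_{k\ge0}$ starts at $0$ and satisfies
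\[P_\om[X_{k+1}=X_k+e\mid X_0,\ldots,X_k]=\om\big(X_k,e,\#\{j\le k\mid X_j=X_k\}\big).\]
The environment is chosen according to a measure $\PP$ with expectation $\EE$. It is called {\it i.i.d.}\ if the sequences of cookies at different sites are i.i.d.; the cookies at one site may depend on each other in any way. The {\it annealed measure} is $P[\cdot]:=\EE[P_\om[\cdot]]$. If $\om(x,e,i)$ does not depend on $i$, the ERW is a random walk in random environment (RWRE).

As in \cite{HS12,ABO16}, we make all random choices in advance. Given $\om$, draw independent {\it arrows} $\alpha(x,i)\in\U$ with laws $\om(x,\cdot,i)$, and let the walk leave $x$ on its $i$-th visit by the step $\alpha(x,i)$. If the environment is i.i.d.\ and a.s.\ elliptic, then under $P$
\begin{equation}\label{hyp}
\begin{array}{l}
\mbox{the {\it stacks} $(\alpha(x,i))_{i\ge1}$, $x\in\Z^d$, are i.i.d., and}\\[1mm]
P[\alpha(0,1)=f_1,\ldots,\alpha(0,k)=f_k]>0\quad\mbox{for all $k\ge1$ and $f_1,\ldots,f_k\in\U$.}
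\end{array}
\end{equation}
This is the only property of the model that we shall use.

For $\ell\in\R^d\setminus\{0\}$ let
\[A_\ell:=\Big\{\lim_{k\to\infty}X_k\cdot\ell=\infty\Big\}.\]
The {\it zero-one law for directional transience} is the statement $P[A_\ell]\in\{0,1\}$.
For i.i.d.\ RWRE the question goes back to Kalikow \cite{Ka81}. Zerner and Merkl \cite{ZM01} answered it for $d=2$, and Zerner \cite{Ze07} simplified their proof. A proof for $d\ge3$ appeared recently in the preprint \cite{OA26}.

For ERW, Kosygina and Zerner \cite[Section 3]{KZ13} proved zero-one laws of Kalikow's type, which concern the union $A_\ell\cup A_{-\ell}$, and raised the problem of a zero-one law for $A_\ell$ itself. Amir, Berger and Orenshtein \cite{ABO16} solved it for $d=1$. For $d\ge2$, directional transience and laws of large numbers are known under conditions on the drifts of the cookies, see e.g.\ \cite{BW03,Ze06,BR07,MPRV12}. We solve the problem in all dimensions without such conditions.

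\begin{theorem}\label{01}
Let $d\ge2$ and $\ell\in\R^d\setminus\{0\}$, and assume {\rm(\ref{hyp})}. Then $P[A_\ell]\in\{0,1\}$. In particular, this holds for ERW in every i.i.d.\ elliptic cookie environment.
\end{theorem}

\begin{theorem}\label{lln}
Let $d\ge2$ and assume {\rm(\ref{hyp})}. Then there is a deterministic $v\in\R^d$ such that $P$-a.s.\ $X_k/k\to v$ as $k\to\infty$.
\end{theorem}

Theorem \ref{01} contains the zero-one laws of \cite{ZM01} and \cite{OA26}, and its proof uses neither of them.

Our starting point is the argument of \cite{ZM01,Ze07}. If the zero-one law fails, two walkers can cross a slab in opposite directions. They are independent as long as their paths are disjoint, and in the plane they can be made to meet. On the other hand, a martingale argument shows that a walker who has gone far in one direction rarely visits a site from which the other direction is likely. This last step uses the quenched Markov property, as does the corresponding step in \cite{OA26}. It breaks down for ERW, since the future of a walker at a meeting point depends on the cookies which he has eaten.

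We proceed as follows. The first walker goes a distance of order $n$ in direction $-\ell$. The second one starts where the first has stopped and tries to go in direction $\ell$. Whenever he falls back, he is restarted just beyond his furthest point. If he is restarted near the first path, then the first walker could have turned around there. The abelian property of the stacks lets us make this precise, and a martingale estimate then shows that the second walker will probably not get far. A restart away from the first path improves his chances only by a constant factor. Hence he needs at least $c\log n$ restarts. However, the rules can be chosen so that each restart has probability at most $\eps$ in a typical environment, while $c$ does not depend on $\eps$. Since there are only polynomially many starting points, this is a contradiction. To make the two estimates compatible, we discard at each meeting what the first walker did after he came to the meeting place.

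Two ideas are shared with \cite{OA26}, where they appeared earlier. One is to replace planarity by starting one path at the endpoint of the other and weighing meetings on many scales against the logarithmic cost of locating this endpoint. The other is to bound the size of regeneration pieces by means of tilted records and truncated means, see Lemmas \ref{slab} and \ref{reg}.

Section 2 collects facts about a single direction. Theorem \ref{01} is proved in Section 3 and Theorem \ref{lln} in Section 4.

\section{Attempts, cut times and regeneration}
We assume (\ref{hyp}) throughout. After scaling $\ell$ and permuting and reflecting the coordinates, we have $\ell\cdot e_1=\|\ell\|_\infty=1$. We call $x\cdot\ell$ the {\it level} of $x$. One step changes the level by at most 1. Everything in this section also applies to $-\ell$, with $-e_1$ in place of $e_1$.

We write $|x|$ for the $\ell^1$-norm, $(\F_k)_{k\ge0}$ for the filtration generated by $X$ alone, and
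\[T_{\ge u}:=\inf\{k\mid X_k\cdot\ell\ge u\},\quad T_{\le u}:=\inf\{k\mid X_k\cdot\ell\le u\},\quad
\kappa:=\min_{e\in\U}P[\alpha(0,1)=e]>0.\]
Let $X^x$ be the walk which starts at $x$ and reads every stack from its beginning. Thus $X=X^0$. For a finite nearest-neighbor path $\pi$ from 0 let $P_\pi:=P[\,\cdot\mid X\mbox{ follows }\pi]$. The condition prescribes finitely many arrows in each stack. Therefore,
\begin{equation}\label{prod}
\begin{array}{l}
\mbox{under $P_\pi$ the stacks are independent, and those}\\
\mbox{from which $\pi$ takes no arrow have their original law.}
\end{array}
\end{equation}
If $\si$ is a stopping time, then on $\{\si<\infty\}$ we have $P[\,\cdot\mid\F_\si]=P_\pi$ with $\pi=(X_0,\ldots,X_\si)$.

The first lemma is deterministic. It is a form of the abelian property \cite{DF91}, which also underlies cycle popping \cite{Wi96}.

\begin{lemma}\label{abel}
{\rm(a)} If $X$ visits $x$ infinitely often, then $X^x$ uses only arrows which $X$ uses.

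{\rm(b)} Let $X_k=z$ and $z\cdot\ell<c\le0$. Suppose that up to time $k$ the walk $X$ has made no step from a level $<c$ to a level $\ge c$. Suppose also that $X^z$ reaches a level $\ge c$, for the first time at the site $w$, without having returned to $z$. Then after time $k$ the walk $X$ reaches $w$, using only arrows which $X^z$ uses on its way to $w$.
\end{lemma}

\begin{proof}
For a set $S$ of arrows let $\out_S(x)$ and $\inn_S(x)$ count the arrows in $S$ which start at $x$ and point to $x$, respectively.

(a) Let $S$ be the set of arrows used by $X$. Then $\inn_S\le\out_S$. Suppose that the first arrow outside $S$ used by $X^x$ starts at $y$. Then $\out_S(y)<\infty$, so $y\ne x$. Hence $X^x$ has entered $y$ along $\out_S(y)+1$ different arrows from $S$, which is impossible.

(b) Let $S$ be the set of arrows used by $X$ in its first $k$ steps, let $S'$ be the set used by $X^z$ on its way to $w$, and let $I:=S\cap S'$. If $x=z$ or $x\cdot\ell\ge c$, then $\inn_I(x)=0$ by assumption. At every other $x$ we have $\inn_S(x)=\out_S(x)$ and $\inn_{S'}(x)=\out_{S'}(x)$. Since $S$ and $S'$ consist of initial segments of the stacks, this gives
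\[\inn_I(x)\le\min\{\out_S(x),\out_{S'}(x)\}=\out_I(x).\]
So $\inn_I\le\out_I$ everywhere, and equality holds because both sides sum to $\#I$. Consequently $D:=S'\setminus S$ satisfies $\out_D(x)=\inn_D(x)+\won_{\{x=z\}}$ for $x\ne w$. If $X$ has used only arrows from $D$ since time $k$ and is now at $x\ne w$, it has therefore left $x$ fewer than $\out_D(x)$ times since time $k$. Thus its next arrow is in $D$ as well. As $D$ is finite, $X$ reaches $w$.
\end{proof}

We say that $X^x$ {\it fails} at the first time $k\ge1$ with $(X^x_k-x)\cdot\ell<1$. The part of $X^x$ before this time is the {\it attempt} from $x$. If it fails, its {\it top} is the first site of maximal level on it. If it never fails, $x$ is called {\it good}. Set
\[G(x):=\{\mbox{$x$ is good}\},\qquad G_a(x):=\{\mbox{the attempt from $x$ visits a level $\ge a$}\},\]
and $p:=P[G(0)]$. These events depend only on the stacks at levels $\ge x\cdot\ell$.

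A time $k\ge0$ is a {\it record time} of a walk if its level at time $k$ is strictly larger than at all earlier times. After a record time $k$ the walk $X$ coincides with $X^{X_k}$ until the latter fails. A record time $k$ for which $X_k$ is good is a {\it cut time}.

\begin{lemma}\label{slab}
Let $n\in\N$ and $\theta\ge1$. Suppose that with probability at least $q$ the walk reaches a level $\ge n$ without leaving the cone $\{x\mid |x|\le\theta\,x\cdot\ell\}$. Then for all $k\in\N$,
\[P\big[\mbox{$X$ visits $\{\|x\|_\infty\ge5k\theta n\}$ before it leaves $\{|x\cdot\ell|<n/2\}$}\big]\le2d(1-q)^k.\]
In particular, a.s., if the level of $X$ stays bounded then $X$ has finite range.
\end{lemma}

\begin{proof}
Fix $e\in\U$ and let $f(x):=x\cdot e+\theta\,x\cdot\ell$. On the part of the cone below level $n$ we have $0\le f<2\theta n$, and one step changes $f$ by at most $2\theta n$. Let $\rho_j$ be the first time with $f(X)\ge4j\theta n$ and let $\zeta$ be the exit time from $\{|x\cdot\ell|<n/2\}$. At time $\rho_j$ the stacks in $\{f\ge f(X_{\rho_j})\}$ are unused. So with conditional probability at least $q$ the walk now gains $n$ levels inside the translated cone, in which case $\zeta\le\rho_{j+1}$. Hence $P[\rho_k<\zeta]\le(1-q)^k$. If $x\cdot e\ge5k\theta n$ and $|x\cdot\ell|<n/2$, then $f(x)\ge4k\theta n$. Summing over $e$ gives the estimate. For the last statement take $\theta=1$ and $q=\kappa^n$, and let $k\to\infty$.
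\end{proof}

The next two lemmas are variants of known facts, cf.\ \cite{SZ99} and \cite[Sections 2--4]{KZ13}. We prove them because we assume only (\ref{hyp}).

\begin{lemma}\label{pos}
{\rm(a)} If $P[\inf_kX_k\cdot\ell>-\infty]>0$, then $p>0$.

{\rm(b)} If $P[\sup_kX_k\cdot\ell=\infty]>0$, then a.s.\ $\sup_k|X_k\cdot\ell|=\infty$.
\end{lemma}

\begin{proof}
(a) Choose $b\in\N$ such that with positive probability $X$ stays at levels $\ge-b$. On this event let $j\in\{0,\ldots,b\}$ be maximal such that $-je_1$ is visited infinitely often, with $j=0$ if there is no such site. By Lemma \ref{abel}(a), $X^{-je_1}$ stays at levels $\ge-b$ and uses only finitely many arrows in $V:=\{-ie_1\mid j<i\le b+1\}$.

By countability we can therefore fix $j$, finite words of arrows for the sites of $V$, and an event $H$ of positive probability which depends only on the stacks outside $V$, with the following property. If $H$ occurs and the stacks in $V$ begin with these words, then $X^{-je_1}$ stays at levels $\ge-b$ and uses no further arrows in $V$. Now put an arrow $e_1$ in front of each word. If $H$ occurs and the stacks in $V$ begin with the new words, then $-(b+1)e_1$ is good. By (\ref{hyp}) this has positive probability.

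(b) Otherwise, by Lemma \ref{slab}, the range is finite with positive probability. Considering the sites which are visited infinitely often, we find a finite set $V\ne\emptyset$ such that with positive probability only finitely many arrows in the stacks of $V$ point out of $V$. After a translation, $V$ lies in the interior of a box $\Lambda\subseteq\{x\cdot\ell\ge0\}$ which has a corner at 0.

Given such stacks in $V$, require that each step of $X$ from a site outside $V$ follows a shortest path in $\Lambda$ to $V$. This prescribes only finitely many arrows outside $V$. So by (\ref{hyp}), $q:=P[X\mbox{ stays in }\Lambda]>0$. If $L>1+\max_{x\in\Lambda}|x|$, then (\ref{prod}) gives $P[T_{\ge(j+1)L}<\infty]\le(1-q)P[T_{\ge jL}<\infty]$ for all $j\ge0$. This contradicts the assumption.
\end{proof}

\begin{lemma}\label{cut}
Let $p>0$. There is a function $\eta$ with $\eta(r)\to0$ as $r\to\infty$ such that for all $b\ge0$ and $r\ge1$,
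\[P\big[T_{\ge b+r}<\infty,\mbox{ there is no cut time $k$ with }b\le X_k\cdot\ell<b+r\big]\le\eta(r).\]
In particular, the probability of visiting a level $\le b$ after $T_{\ge b+r}$ is at most $\eta(r)$, and on $\{\sup_kX_k\cdot\ell=\infty\}$ a.s.\ there are infinitely many cut times and $A_\ell$ occurs.
\end{lemma}

\begin{proof}
Let $h(x)$ be the level of the top of the attempt from $x$ minus the level of $x$, with $h(x)=\infty$ if $x$ is good. Set $\rho_1:=T_{\ge b}$. If $\rho_i$ and $h_i:=h(X_{\rho_i})$ are finite, let $\rho_{i+1}$ be the first time at which the level is $\ge X_{\rho_i}\cdot\ell+h_i+1$. By then the $i$-th attempt has failed, so the $\rho_i$ are stopping times. They are record times, and given $\F_{\rho_i}$ the variable $h_i$ has the law of $h(0)$.

Let $r>(k+1)(L+2)$. On the event in question, either $h_1,\ldots,h_k\le L$, or $L<h_i<\infty$ for some $i\le k$. Its probability is thus at most $(1-p)^k+kP[L<h(0)<\infty]$. Choose first $k$ and then $L$ large.
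\end{proof}

\begin{lemma}\label{reg}
Let $P[A_\ell]>0$. Then $p>0$ and a.s.\ $G(0)\subseteq A_\ell$. Under $\hat P:=P[\,\cdot\mid G(0)]$ the pieces of $X$ between successive cut times, shifted to the origin, are i.i.d., and the gain $W$ in level along a piece has finite mean. Under $P[\,\cdot\mid A_\ell]$ the shifted path after the first cut time has law $\hat P$. Moreover,
\begin{equation}\label{poly}
\lim_{n\to\infty}\hat P\Big[\max_{k\le T_{\ge2n}}|X_k|>n^3\Big]=0.
\end{equation}
\end{lemma}

\begin{proof}
The first statement follows from Lemmas \ref{pos} and \ref{cut}. Next we argue as in \cite{SZ99}. If $k$ is a cut time, then $X_0,\ldots,X_k$ determine which earlier times are cut times. So the event that the path up to the $j$-th cut time equals a given path $\pi$ with endpoint $x$ is either empty or equal to $\{X\mbox{ follows }\pi\}\cap G(x)$. In the latter case $\pi$ uses only stacks below the level of $x$. This gives the statements about the laws.

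Clearly $W\ge1$. The times $T_{\ge j}$, $j\in\N$, are distinct, and $\hat P[T_{\ge j}\mbox{ is a cut time}]=P[G_j(0)]\ge p$. Hence $\hat E[W]\le1/p$ by the elementary renewal theorem.

Let $R_i\ge1$ be the largest distance of a site of the $i$-th piece from the first site of this piece. For $u\ge1$ set $\psi(u):=\hat E[R_1\wedge u]$, $\theta:=4\psi(u)$ and $n:=\lfloor u/\theta\rfloor$. Since $\psi(u)=o(u)$, we have $n\to\infty$ as $u\to\infty$. By the maximal ergodic inequality, with $\hat P$-probability at least $1/2$,
\[\sum_{i\le j}(R_i\wedge u)\le\theta j/2\qquad\mbox{for all $j\ge1$.}\]
For $j\le n$ the right-hand side is less than $u$, so on this event $\sum_{i\le j}R_i\le\theta j/2$. Every site other than $0$ in the $j$-th piece has level at least $\max\{j-1,1\}\ge j/2$. Thus the first $n$ pieces lie in the cone of Lemma \ref{slab}, which applies with $q=p/2$.

With $\hat P$-probability tending to 1 the first $n':=\lfloor pn/4\rfloor$ pieces lie in $\{|x\cdot\ell|<n/2\}$. Since $\theta n\le u$, we get for fixed $k$ and $u\to\infty$,
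\[1-\big(1-\hat P[R_1>10dku]\big)^{n'}\le\delta_k+o(1),\qquad\mbox{where }\delta_k:=2d(1-p/2)^k/p.\]
If $\delta_k<1/2$, this implies $\limsup_un'\hat P[R_1>10dku]\le2\delta_k$. Since $n'\sim pu/(16\psi(u))$ and $\psi$ is nondecreasing,
\[\limsup_{u\to\infty}\frac{u\,\hat P[R_1>u]}{\psi(u)}\le\frac{320\,dk\,\delta_k}{p}.\]
Letting $k\to\infty$ shows that the left-hand side vanishes. As $\psi(u)=\int_0^u\hat P[R_1>t]\,dt$, it follows that $\psi(u)=O(u^{1/4})$. Therefore $\hat P[R_1>u]=O(u^{-3/4})$ and $\hat E[\sqrt{R_1}]<\infty$. Finally, for any $n\in\N$ the probability in (\ref{poly}) is at most $\hat P[R_1+\ldots+R_{2n}>n^3]\le2n^{-1/2}\hat E[\sqrt{R_1}]$.
\end{proof}

\section{A two-walker proof of Theorem \ref{01}}
Suppose that $0<P[A_\ell]<1$. Then $p>0$, and by Lemma \ref{cut} the level is bounded above with positive probability. Let $G^-$ be the event that $0$ is good for the direction $-\ell$. Lemma \ref{pos}(a), applied to $-\ell$, gives $p_-:=P[G^-]>0$. By Lemma \ref{pos}(b) and Lemma \ref{cut} for $-\ell$, a.s.\ $G^-\subseteq A_{-\ell}$. Thus Lemmas \ref{cut} and \ref{reg} hold in both directions. From now on $\eta$ is the function which belongs to $-\ell$.

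Let $0<\eps<1/2$. It will be chosen at the end, depending only on $d$, $p$ and $\kappa$. For $M\in\N$ and $y\in\Z^d$ let $\Gamma(y)$ be the event that $X^y$ does not fail in its first $M$ steps. With $\hat y:=y+Me_1$ define
\begin{eqnarray*}
B(y)&:=&\{x\in\Z^d\mid |x-y|\le M\},\\
\Delta(y)&:=&\{x\in\Z^d\mid |x-\hat y|\le2M,\ (x-\hat y)\cdot\ell\le0\},\\
Z(y)&:=&\{x\in\Z^d\mid |x-\hat y|\le M,\ 0<(x-\hat y)\cdot\ell\le1\}.
\end{eqnarray*}
The half-ball $\Delta(y)$ contains $B(y)$ and $Z(y)-e_1$. It is connected: from $\hat y+x$ one gets to $\hat y$ within $\Delta(y)$ by reducing to zero first the coordinates with $x_i\ell_i\ge0$ and then the others.
We fix $M$ so large that
\begin{equation}\label{M}
P[G(0)^c\mid\Gamma(0)]\le\eps\qquad\mbox{and}\qquad P[\mbox{no site of $Z(0)$ is good}]\le\eps.
\end{equation}
The first bound holds for large $M$ because $\Gamma(0)\searrow G(0)$. For the second, note that $\#Z(0)\to\infty$ since $d\ge2$. Approximating $G(0)$ by events which depend on finitely many stacks shows that the covariance of $G(x)$ and $G(x')$ tends to 0 as $|x-x'|\to\infty$. By Chebyshev's inequality the proportion of good sites in $Z(0)$ tends to $p$ in probability. We set
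\[\gamma:=\kappa^{\#\Delta(0)}/\#Z(0).\]

{\it The first walker.}
Let $N\in\N$ satisfy $2^N\ge M+1$, and let $n:=4^N$. The first walker is $X$, stopped at $T:=T_{\le-s}$, where $s\in\{n,\ldots,2n-1\}$ will be chosen shortly. For powers of two $t,m$ with $2^N\le t\le m/8$ and $m\le n$ consider the event
\[D_s(t,m):=\big\{\exists k:\ T_{\le-s+t}\le k<T_{\le-s-t},\ X_k\cdot\ell\ge-s+m/2\big\}\]
that he turns around near level $-s$ and goes back a distance of order $m$. We claim that
\begin{equation}\label{turn}
\frac1n\sum_{s=n}^{2n-1}P[D_s(t,m)]\le\frac{8t}{m}\,\frac{\eta(m/8)}{p_-}.
\end{equation}
Split $\{n,\ldots,2n-1\}$ into progressions $s_j=s_0+2tj$, $0\le j<m/(8t)$. For one of them let $\nu$ be the number of $j$ for which $D_{s_j}(t,m)$ occurs. Each of these events requires the walk to return above level $-s_0+m/4$ after it has reached a level $\le-s_0+m/8$. So $P[\nu\ge1]\le\eta(m/8)$ by Lemma \ref{cut}. The events refer to successive time intervals. The beginning of each interval is, with conditional probability $p_-$, a cut time for $-\ell$, and then none of the remaining events occurs. Hence $P[\nu\ge i+1]\le(1-p_-)P[\nu\ge i]$ for $i\ge1$, and $E[\nu]\le\eta(m/8)/p_-$. This proves (\ref{turn}).

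We call a scale $m\in\{2^{N+1},2^{N+2},\ldots,2^{2N}\}$ {\it regular} if $T<\infty$ and the following two conditions hold.
\begin{itemize}
\item[(R1)] For some $c\in[-s+m/2,-s+m]$ the walk makes no step from a level $<c$ to a level $\ge c$ up to time $T$.
\item[(R2)] $P[D_s(t,m)\mid\F_k]\le\gamma\sqrt{t/m}$ for all $k\le T$ and all powers of two $t\in[2^N,m/8]$.
\end{itemize}
By Lemma \ref{cut}, the probability that $G^-$ occurs and (R1) fails is at most $\eta(m/2)$. By Doob's maximal inequality and (\ref{turn}), the probability that (R2) fails is, averaged over $s$, at most
\[\sum_t\frac{8\,\eta(m/8)}{\gamma\,p_-}\sqrt{t/m}\le\frac{10\,\eta(m/8)}{\gamma\,p_-}.\]
Both bounds tend to 0 as $N\to\infty$, uniformly over the $N$ scales. By Markov's inequality and (\ref{poly}) for $-\ell$, we can therefore choose $s$, for all large $N$, such that the $\F_T$-measurable event
\[\mathcal R:=\{T<\infty,\ |X_T|\le n^3,\ \mbox{at least $N/2$ scales are regular}\}\]
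satisfies
\begin{equation}\label{R}
P[\mathcal R]\ge p_-/2.
\end{equation}

{\it The second walker.}
Suppose that $T<\infty$ and that $X_0,\ldots,X_T$ are given. For $k\le T$ let $Q_k:=P_{(X_0,\ldots,X_k)}$ be the law of the stacks given the first $k$ steps. We describe the restarts of the second walker by a Markov chain $(\xi_r)_{r\ge0}$. Its states are an absorbing state $\partial$, which stands for escape, and the pairs $(y,k)$ with $y\in\Z^d$, $y\cdot\ell>-s-1$ and $0\le k\le T$. Here $y$ is the point of restart and $k$ is the length of the part of the first path which is still remembered.

The state $(y,k)$ is {\it free} if $B(y)$ contains none of $X_0,\ldots,X_k$. Otherwise it is a {\it meeting}. The chain starts at the meeting $\xi_0:=(X_T,T)$. A transition from $(y,k)$ uses a new sample of all stacks, as follows.
\begin{itemize}
\item If $(y,k)$ is free, set $k':=k$. Sample the stacks from $Q_{k'}[\,\cdot\mid\Gamma(y)]$ and run the attempt from $y$.
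\item If $(y,k)$ is a meeting, let $k'\le k$ be the first time at which $X$ is in $\Delta(y)$. Sample the stacks from $Q_{k'}$ and run the attempts from all sites of $Z(y)$. Each of them reads these stacks from the beginning.
\end{itemize}
If some attempt never fails, the next state is $\partial$. Otherwise it is $(x+e_1,k')$, where $x$ is the highest of the tops of the attempts, ties being broken lexicographically. Since $\Gamma(y)$ depends only on the stacks in $B(y)$, (\ref{prod}) gives
\begin{equation}\label{free}
Q_k[\Gamma(y)]=P[\Gamma(0)]\ge p\qquad\mbox{if $(y,k)$ is free.}
\end{equation}
We write $P$ also for the joint law of $X$ and the chain.

\begin{lemma}\label{few}
For all $r\ge1$, \ $P[T<\infty,\ |X_T|\le n^3,\ \xi_r\ne\partial]\le(2n^3+1)^d(2\eps)^r$.
\end{lemma}

\begin{lemma}\label{many}
There is a constant $C>1$, depending only on $p$ and $\kappa$, such that on $\mathcal R$ for all $r\ge0$, \ $P[\xi_r=\partial\mid\F_T]\le C^{r+1}2^{-N/16}$.
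\end{lemma}

These two lemmas imply the theorem. Indeed, define $\beta>0$ by $C^\beta=2^{1/32}$, choose $\eps$ with $(2\eps)^\beta\le2^{-7d}$, and let $r:=\lfloor\beta N\rfloor$. Together with (\ref{R}) and $n^3=2^{6N}$ we obtain for all large $N$,
\[\frac{p_-}{2}\big(1-C2^{-N/32}\big)\le P[\mathcal R,\ \xi_r\ne\partial]\le\frac{3^d}{2\eps}\,2^{-dN},\]
which is impossible. It remains to prove the lemmas.

\begin{proof}[Proof of Lemma \ref{few}]
Fix sites $y_0,\ldots,y_r$ with strictly increasing levels, and give each $i<r$ one of the labels ``free'' and ``meeting''. We estimate the probability that $T<\infty$ and that the chain passes through these sites with these labels. Set $\si_{-1}:=T$, and for $0\le i<r$ make the following definitions.
\begin{itemize}
\item If $i$ is labeled ``free'', let $\si_i:=\si_{i-1}$ and $b_i:=1/P[\Gamma(0)]$. Let $F_i$ be the event that $\Gamma(y_i)$ occurs and the attempt from $y_i$ fails with top $y_{i+1}-e_1$.
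\item Otherwise let $\si_i$ be the minimum of $\si_{i-1}$ and the hitting time of $\Delta(y_i)$ by $X$, and let $b_i:=1$. Let $F_i$ be the event that all attempts from $Z(y_i)$ fail and their highest top is $y_{i+1}-e_1$.
\end{itemize}
Since the sites and labels are fixed, $\si_0\ge\si_1\ge\ldots$ are stopping times. By the definition of the chain and (\ref{free}), the probability in question is at most
\[b_0\cdots b_{r-1}\,E[\Phi_0\cdots\Phi_{r-1}],\qquad\mbox{where }\Phi_i:=\won_{\{\si_i<\infty\}}P[F_i\mid\F_{\si_i}].\]
The event $F_i$ depends only on the stacks with levels in $[y_i\cdot\ell,\,y_{i+1}\cdot\ell)$. These slabs are disjoint, so by (\ref{prod}) the $F_i$ are independent under $P$ and under every $P_\pi$. For
$\Psi_i:=\won_{\{\si_i<\infty\}}P[F_0\cap\ldots\cap F_i\mid\F_{\si_i}]$
this and $\si_{i+1}\le\si_i$ give
\[E[\Psi_i\mid\F_{\si_{i+1}}]\,\Phi_{i+1}\le P[F_0\cap\ldots\cap F_i\mid\F_{\si_{i+1}}]\,\Phi_{i+1}=\Psi_{i+1}.\]
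All of $\Phi_{i+1},\ldots,\Phi_{r-1}$ are $\F_{\si_{i+1}}$-measurable. Therefore $E[\Psi_i\Phi_{i+1}\cdots\Phi_{r-1}]$ is nondecreasing in $i$. As $\Psi_0=\Phi_0$,
\[E[\Phi_0\cdots\Phi_{r-1}]\le E[\Psi_{r-1}]\le P[F_0]\cdots P[F_{r-1}].\]
By (\ref{M}), the sum of $b_iP[F_i]$ over $y_{i+1}$ is at most $\eps$ for each of the two labels. Now sum successively over $y_r,\ldots,y_1$ and the labels, and finally over $y_0$ with $|y_0|\le n^3$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{many}]
Fix a path $X_0,\ldots,X_T$ in $\mathcal R$. Let $m_1<\ldots<m_J$ be its regular scales, so that $J\ge N/2$, and let $a_j:=-s+m_j$. For a state $\xi=(y,k)$ and $1\le j\le J$ define
\[\iota(\xi):=\#\{i\mid a_i\le y\cdot\ell\},\qquad
w_j(\xi):=\left\{\begin{array}{ll}
Q_{k}[G_{a_j}(y)]&\mbox{if $\xi$ is free,}\\[1mm]
1\wedge\sum_{z\in Z(y)}Q_{k'}[G_{a_j}(z)]&\mbox{if $\xi$ is a meeting,}
\end{array}\right.\]
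with $k'$ as in the transition rule. Set $\iota(\partial):=J$, $w_j(\partial):=1$ and $w_0:\equiv1$, and let
\[V(\xi):=\sum_{j=0}^J2^{j/8}\sqrt{w_j(\xi)}.\]
We shall show that a transition increases the mean of $V$ at most by a factor $C$.

We first prove that there is a numerical constant $c_0\ge1$ such that
\begin{equation}\label{meet}
V(\xi)\le c_0\,2^{\iota(\xi)/8}\qquad\mbox{if $\xi$ is a meeting or $\xi=\partial$.}
\end{equation}
Let $\xi=(y,k)$ be a meeting, $\iota:=\iota(\xi)$ and $\iota+5\le j\le J$. Set $t:=2m_{\iota+1}$ and $m:=m_j$. Then $m\ge2^{j-\iota-2}t\ge8t$. We have $-s-1<y\cdot\ell<-s+t/2$ and $M+1\le t/2$. Hence all sites of $\Delta(y)\cup Z(y)$ have levels in $(-s-t,-s+t)$, and
\[T_{\le-s+t}\le k'\le T.\]
Let $c$ be as in (R1) for the scale $m$. Then $-s+t<-s+m/2\le c\le a_j\le0$.

For $z\in Z(y)$ choose a self-avoiding path in $\Delta(y)$ from $X_{k'}$ to $z-e_1$, and extend it by the step to $z$. At time $k'$ no arrow in $\Delta(y)$ has been used. So with $Q_{k'}$-probability at least $\kappa^{\#\Delta(0)}$ the first arrows in $\Delta(y)$ lead the walk along this path after time $k'$. By (\ref{prod}) this event is independent of $G_{a_j}(z)$, which depends only on stacks above $\Delta(y)$.

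If both events occur, the walk arrives at $z$ without ever having stepped from a level $<c$ to a level $\ge c$. By Lemma \ref{abel}(b) it then reaches a level $\ge c$ without going below the level of $z$. Thus $D_s(t,m)$ occurs. Summing over $z$ and using (R2) at time $k'$ we get
\[w_j(\xi)\le\gamma^{-1}Q_{k'}[D_s(t,m)]\le\sqrt{t/m}\le2^{-(j-\iota-2)/2}.\]
Since always $w_j\le1$, (\ref{meet}) holds for meetings with $c_0:=\sum_{i\in\Z}2^{i/8}\min\{1,2^{-(i-4)/4}\}$. It holds for $\partial$ with the same constant.

Now let $\xi=(y,k)$ be any state other than $\partial$ and let $\xi'$ be the next state. We write $P_\xi$ and $E_\xi$ for probability and expectation with respect to this transition.

Suppose that $\iota(\xi')\ge j+1$, where $1\le j<J$. Then one of the attempts has visited a level $\ge a_j$. If $\xi'\ne\partial$, this follows from $a_{j+1}-1\ge a_j$. If $\xi'=\partial$, it holds a.s.\ because $Q_{k'}\ll P$ and the attempt from a good site a.s.\ exceeds every level by Lemma \ref{reg}. With (\ref{free}) we obtain $P_\xi[\iota(\xi')\ge j+1]\le w_j(\xi)/p$, and this is trivially true for $j=0$. Therefore, by (\ref{meet}),
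\begin{equation}\label{notfree}
E_\xi[V(\xi'),\ \xi'\mbox{ is a meeting or }\partial]\le c_0\bigg(1+\sum_{j=0}^{J-1}2^{(j+1)/8}\,\frac{w_j(\xi)}{p}\bigg)\le\frac{3c_0}{p}\,V(\xi).
\end{equation}

For free $\xi'$ we claim that
\begin{equation}\label{weak}
P_\xi[\xi'\mbox{ is free},\ w_j(\xi')\ge\lambda]\le\frac{w_j(\xi)}{p\kappa\lambda}\qquad\mbox{for $0<\lambda\le1$ and $0\le j\le J$.}
\end{equation}
We may assume $w_j(\xi)<1$, and in particular $j\ge1$. Let $u(x):=Q_{k'}[G_{a_j}(x)]$ and
\[U:=\{x\in\Z^d\setminus\{X_0,\ldots,X_{k'}\}\mid u(x+e_1)\ge\lambda\}.\]
For $z\in\Z^d$ let $\rho_z$ be the first record time of the attempt from $z$ at which it is in $U$. Partition $\{\rho_z<\infty\}$ according to the path $\pi$ of the attempt up to time $\rho_z$. If $\pi$ ends at $x$, the three events
\[\{X^z\mbox{ follows }\pi\},\qquad\{\alpha(x,1)=e_1\},\qquad G_{a_j}(x+e_1)\]
depend on the stacks below the level of $x$, at $x$, and above the level of $x$, respectively. By (\ref{prod}) they are independent under $Q_{k'}$. Since $x\in U$, the last two have probabilities at least $\kappa$ and $\lambda$. The intersection of all three is contained in $G_{a_j}(z)$. Summing over $\pi$ gives
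\begin{equation}\label{stop}
Q_{k'}[\rho_z<\infty]\le\frac{u(z)}{\kappa\lambda}.
\end{equation}
If $\xi'=(x+e_1,k')$ is free and $w_j(\xi')\ge\lambda$, then $x\in U$. Moreover, $x$ is the top of one of the attempts, and a top is visited at a record time. So $\rho_z<\infty$ for the starting point $z$ of this attempt. Thus (\ref{weak}) follows from (\ref{stop}), by (\ref{free}) if $\xi$ is free and by summing over $z\in Z(y)$ if $\xi$ is a meeting.

Since $\int_0^\infty\min\{1,A/t^2\}\,dt=2\sqrt A$ for $A\ge0$, (\ref{weak}) yields
\[E_\xi\Big[\sqrt{w_j(\xi')},\ \xi'\mbox{ is free}\Big]\le2\sqrt{w_j(\xi)/(p\kappa)}.\]
We multiply by $2^{j/8}$, sum over $j$ and add (\ref{notfree}). The result is
\[E_\xi[V(\xi')]\le C\,V(\xi),\qquad\mbox{where }C:=\frac{3c_0}{p}+\frac{2}{\sqrt{p\kappa}}.\]
This also holds for $\xi=\partial$. The initial state is a meeting with $\iota(\xi_0)=0$, so $V(\xi_0)\le c_0\le C$ and the mean of $V(\xi_r)$ is at most $C^{r+1}$. As $V(\partial)\ge2^{J/8}\ge2^{N/16}$, Markov's inequality completes the proof of the lemma, and hence of Theorem \ref{01}.
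\end{proof}

\section{A law of large numbers}
To prove Theorem \ref{lln} we consider each $\ell\in\U$ separately. By Theorem \ref{01}, $P[A_\ell]$ is 0 or 1.

Suppose that $P[A_\ell]=1$. Between two successive cut times the level lies between its values at these times. Hence Lemma \ref{reg} and the strong law give $X_k\cdot\ell/k\to\hat E[W]/\hat E[\tau]$ a.s., where $\tau$ is the duration of a piece and the limit is 0 if $\hat E[\tau]=\infty$. The same applies if $P[A_{-\ell}]=1$. If neither holds, the next lemma, applied to $\ell$ and $-\ell$, shows that the limit is 0. Thus Theorem \ref{lln} follows from this lemma, which adapts the counting argument of \cite{Ze02} from RWRE to stacks.

\begin{lemma}
If $\ell\in\U$ and $P[A_\ell]=0$, then a.s.\ $\limsup_kX_k\cdot\ell/k\le0$.
\end{lemma}

\begin{proof}
If $p>0$, the level is a.s.\ bounded above by Lemma \ref{cut}. So let $p=0$. Then it is a.s.\ unbounded below by Lemma \ref{pos}(a). Write $T_j:=T_{\ge j}$, and for integers $j\ge0$ and $L>r\ge1$ let
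\[H_j(r,L):=\{T_{j+L}<\infty,\ X_k\cdot\ell\ge j\mbox{ for all }k\in[T_j+r,T_{j+L}]\}.\]
Let $q(r,L)$ be the maximum of $P_\pi[H_0(r,L)]$ over the finitely many paths $\pi$ with $r$ steps. Since $P_\pi\ll P$ and $T_L\ge L$, we have $q(r,L)\to0$ as $L\to\infty$.

Condition on the walk up to time $T_j+r<\infty$, and let $\pi$ consist of its last $r$ steps, shifted to the origin. The unused parts of the stacks at levels $\ge j$ then have, up to this shift, the same law as those at levels $\ge0$ under $P_\pi$ at time $r$. They decide whether $H_j(r,L)$ occurs. Hence $P[H_j(r,L)\mid\F_{T_j}]\le q(r,L)$. Moreover, $H_j(r,L)\in\F_{T_{j+L}}$. The strong law for bounded martingale differences, applied to each residue class of $j$ modulo $L$, gives
\begin{equation}\label{dens}
\limsup_{n\to\infty}\frac1n\sum_{j<n}\won_{H_j(r,L)}\le q(r,L)\qquad\mbox{a.s.}
\end{equation}

Fix $K\in\N$. It suffices to show that a.s.\ $T_n\le Kn$ holds for only finitely many $n$. Set $r_1:=1$, and for $i=1,\ldots,2K+1$ choose $L_i>r_i$ with $q(r_i,L_i)\le1/4$ and put $r_{i+1}:=4KL_i$. If $T_n\le Kn$, then
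\[\sum_{j=0}^{n-L_i}(T_{j+L_i}-T_j)\le L_iT_n\le KL_in,\]
so at most $n/4$ of these $j$ satisfy $T_{j+L_i}-T_j\ge r_{i+1}$. By (\ref{dens}), for at least $n/2-o(n)$ values of $j\le n-L_i$ we have $T_{j+L_i}<T_j+r_{i+1}$ while $H_j(r_i,L_i)$ does not occur.

For each such $j$ the walk is below level $j$ at some time in $[T_j+r_i,T_{j+L_i}]$. It is therefore on level $j$ at some time in $[T_j+r_i,T_j+r_{i+1})$ before $T_n$. Different pairs $(i,j)$ give different times. Hence $T_n\ge(2K+1)(n/2-o(n))$, which contradicts $T_n\le Kn$ if $n$ is large.
\end{proof}

{\bf Open problems:} (1) Lemma \ref{abel} is not available when the step from $x$ may also depend on the history of the walk at the neighbors of $x$. Does the zero-one law hold for uniformly elliptic, translation invariant walks of this kind? (2) Let $d\ge2$ and let the environment be i.i.d.\ and uniformly elliptic. Suppose that for some $i_0$ all cookies with index $i>i_0$ are uniform on $\U$. Does $P[A_\ell]=1$ imply $v\cdot\ell>0$?

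\end{document}
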